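\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\newtheorem{remark}[lem]{Remark}
\newtheorem{question}[lem]{Question}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\B{\mathbb{B}}
\def\Hy{\mathbb{H}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\CO{\mathcal{CO}}
\def\OC{\mathcal{OC}}
\def\fuk{\mathcal{F}uk}
\def\w{\omega}
\def\e{\epsilon}
\def\bs{\backslash}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ip}[1]{\langle #1\rangle}

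\begin{document}

\title{Split generation of Fukaya categories of compact ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fukaya category of a compact arithmetic complex hyperbolic surface is split generated by finitely many immersed minimal Lagrangians, that it is homologically smooth, and that its Hochschild cohomology is the cohomology ring of the surface. This includes every fake projective plane. The same holds for compact arithmetic ball quotients of the first type in all dimensions, for compact quotients of the polydisc and, in characteristic two, for compact Shimura varieties of the standard unitary, symplectic and orthogonal types. The proof uses no mirror. It carries the equivariant point of view of Wu \cite{Wu} from finite covers to the universal cover.
\end{abstract}

\maketitle

\section{Introduction}

A collection of Lagrangians in a closed symplectic manifold $X$ \emph{resolves the diagonal} if the unit lies in the image of its open-closed map. Abouzaid \cite{AbGen} introduced this condition and showed that it implies split generation. It also implies that the Fukaya category is homologically smooth and, as Kontsevich predicted \cite{Kon}, that its Hochschild cohomology is the quantum cohomology of $X$; see \cite{Gan} and the general treatment in \cite{AFOOO}. The difficulty is to find such a collection. The usual sources are a mirror, a Lefschetz pencil, or a Hamiltonian group action \cite{Sher,EL}.

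Coverings are another source. Ritter and Smith \cite{RS} lifted generators to finite covers. Wu \cite{Wu} descended them to finite quotients, using equivariant Lagrangians upstairs in place of immersed ones downstairs. He applied this to tori covered by products of elliptic curves, for which generators had been found by Abouzaid and Smith \cite{AS10}. In both directions one has to know the answer for one manifold in the commensurability class.

This paper treats the curved counterparts of tori, the compact quotients $X=\Gamma\bs D$ of a bounded symmetric domain. When $D$ is the disc, the Fukaya category was computed by Seidel \cite{SeiG2} and Efimov \cite{Ef}. For an irreducible quotient of higher dimension we know of no proposed mirror, and of no finite cover on which generators have been found. We work on $D$ itself. As in \cite{Wu}, the objects of $\fuk(X)$ may be immersed provided that their lifts are embedded (Definition \ref{d:brane}).

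Our main result concerns quotients of the ball $\B^2\subset\C^2$.

\begin{thm}\label{t:surface}
Let $X=\Gamma\bs\B^2$ be a compact complex hyperbolic surface. Assume that $\Gamma$ is arithmetic, or that $X$ contains no closed immersed totally geodesic Lagrangian. Then, over any field, there is a finite collection $\cA$ of closed immersed minimal Lagrangians for which the closed-open map
\[
\CO\colon H^*(X;\Lambda)\longrightarrow HH^*(\cA)
\]
is injective.
\end{thm}

Fake projective planes are arithmetic \cite{Kl,Ye}, so the theorem applies to all of them. There the Lagrangians in $\cA$ must have double points. Indeed, they have genus at least two, whereas an embedded oriented Lagrangian in a fake projective plane is rationally null-homologous and hence a torus.

In higher dimensions we use totally geodesic Lagrangians.

\begin{thm}\label{t:higher}
The conclusion of Theorem \ref{t:surface} holds, with $\cA$ totally geodesic, for a compact quotient $X=\Gamma\bs D$ in each of the following cases.
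\begin{enumerate}[(1)]
\item $D=\B^n$, $\Gamma$ is arithmetic, and $X$ contains a closed immersed totally geodesic Lagrangian. This includes all lattices of the first type.
\item $D$ is a polydisc.
\item The field has characteristic two, $\Gamma$ is an arithmetic lattice in a product of groups $SU(p,q)$, $Sp(2g,\R)$ and $SO_0(m,2)$, and some standard real form of $D$ closes up in $X$ (Section \ref{s:closed}). This includes all torsion-free cocompact lattices in $Sp(2g,\R)$, $g\ge2$.
\end{enumerate}
\end{thm}

The general theory, recalled in Theorem \ref{t:standard}, turns injectivity into the following statement.

\begin{cor}\label{c:main}
In the situation of Theorem \ref{t:surface} or \ref{t:higher}, $\cA$ resolves the diagonal and split generates $\fuk(X)$. The category $\fuk(X)$ is smooth and proper, and
\[
HH_{*-n}(\fuk(X))\xrightarrow{\ \OC\ }H^*(X;\Lambda)\xrightarrow{\ \CO\ }HH^*(\fuk(X))
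\]
are isomorphisms. In particular, every nonzero object has nonzero Floer cohomology with a member of $\cA$.
\end{cor}

Both theorems come from a criterion in which arithmetic plays no role. A \emph{real form} of $D$ is a complete connected totally geodesic Lagrangian. We call it \emph{approximable} if it is a limit, on compact sets and at infinity, of lifts of closed minimal Lagrangians in $X$ (Definition \ref{d:close}).

\begin{thm}[Theorem \ref{t:criterion}]\label{t:introcrit}
Let $D$ be a product of balls. If every translate of the product of the real balls is approximable, then $\CO$ is injective for a finite collection of closed minimal Lagrangians in $X$.
\end{thm}

The proof builds a Hochschild cycle one simplex at a time. The model is the theorem of Gerstenhaber and Schack that the cohomology of a simplicial complex is the Hochschild cohomology of its incidence algebra \cite{GS}. We triangulate the flag bundle of $X$ finely, and near each simplex of its cover we place finitely many Lagrangian planes of $D$. On a small scale these look like products of lines in $\C^n$, whose Floer theory is governed by a tensor product of quivers of type $A$. The corresponding Hochschild complexes behave like chains on contractible sets, so an acyclic carrier argument produces $\Gamma$-equivariant cycles. These descend to $X$ once each Lagrangian is replaced by a large finite cover. The descent needs the number of rigid polygons with given corners to be finite. This is where curvature is used: on a torus such polygons form theta series.

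To verify the hypothesis for surfaces, we turn the surface subgroups of Kahn, Labourie and Mozes \cite{KLM} into minimal Lagrangians and apply Ratner's theorem.

We do not treat non-arithmetic surfaces that contain a closed totally geodesic Lagrangian, or higher-dimensional ball quotients that contain none. For irreducible domains of higher rank our argument is limited to characteristic two. This leaves the following open.

\begin{question}
Does every compact quotient of a bounded symmetric domain carry a collection of Lagrangians that resolves the diagonal?
\end{question}

\textbf{Notation:}
\begin{itemize}
\item $D$ is a bounded symmetric domain of complex dimension $n$, with its K\"ahler--Einstein form $\w$, and $G$ is the identity component of its isometry group.
\item $\overline D$ is the visual compactification of $D$, and $B(x,r)$ is a metric ball.
\item $\Lambda$ is the Novikov field over a field $\Bbbk$, and $V^\vee$ is the $\Lambda$-linear dual of $V$.
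\end{itemize}

\textbf{Standing Assumption:} $\Gamma\subset G$ is a torsion-free cocompact lattice and $X=\Gamma\bs D$. Closed Lagrangians are oriented, and spin unless $\Bbbk$ has characteristic two. The category $\fuk(X)$ is $\Z/2$-graded.

\section{Algebraic Preliminaries}

In this section we study the Hochschild cohomology of certain directed categories. The outcome is Proposition \ref{p:pencil}, which serves as the local model later on.

\subsection{Hochschild cochains and words}

Let $\cA$ be an $A_\infty$-category whose morphism spaces have finite bases. A \emph{word} consists of objects $L_0,\dots,L_k$, $k\ge0$, and a symbol
\[
w=(y;x_k,\dots,x_1),
\]
where $x_a$ is a basis element of $hom(L_{a-1},L_a)$ and $y$ is a basis element of $hom(L_0,L_k)$. Let $Z(\cA)$ be the space of finite linear combinations of words. A Hochschild cochain $\psi$ is the same as a linear function on $Z(\cA)$: its value on $w$ is the coefficient of $y$ in $\psi(x_k,\dots,x_1)$. The Hochschild differential is the transpose of
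\begin{equation}\label{e:partial}
\begin{aligned}
\partial w={}&\sum_{a<b,\ z}\pm\ip{\mu(x_b,\dots,x_{a+1}),z}\,(y;x_k,\dots,x_{b+1},z,x_a,\dots,x_1)\\
&+\sum_{a\le b,\ z}\pm\ip{\mu(x_k,\dots,x_{b+1},z,x_a,\dots,x_1),y}\,(z;x_b,\dots,x_{a+1}),
\end{aligned}
\end{equation}
where $z$ runs over the basis of $hom(L_a,L_b)$. In a Fukaya category, each term counts polygons all of whose corners except $z$ are letters of $w$.

\subsection{Directed categories}

We call a cohomologically unital $A_\infty$-category $\cB$ \emph{directed} if its objects form a finite totally ordered set, its morphism spaces have finite-dimensional cohomology, $hom(s,t)=0$ for $s>t$, and $H^*hom(s,s)=\Lambda$. Its \emph{forward part} is the non-unital subcategory of morphisms with $s<t$. Quasi-isomorphisms are understood to be the identity on objects. Let
\[
C^*_<(\cB)=\prod_{t_0<\dots<t_k}Hom\bigl(hom(t_{k-1},t_k)\otimes\dots\otimes hom(t_0,t_1),\,hom(t_0,t_k)\bigr)[-k]
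\]
be the quotient of the Hochschild complex given by strictly increasing sequences, including those with $k=0$.

\begin{lem}\label{l:directed}
The complex $C^*_<(\cB)$ computes $HH^*(\cB)$, which is finite-dimensional. This space, and its restriction maps to full subcategories, depend only on the quasi-isomorphism type of the forward part.
\end{lem}

\begin{proof}
A quasi-isomorphism $\cB\to\cB'$ gives maps from $C_<^*(\cB)$ and $C^*_<(\cB')$ to the analogous complex for $\cB$ with coefficients in $\cB'$. They are quasi-isomorphisms, by the finite filtration by length, and they commute with restriction.

By \cite[Lemma 2.1]{Seidelbook} we may therefore assume that $\cB$ is strictly unital. The forward part and the units then span a quasi-isomorphic subcategory. This subcategory is determined by the forward part, and for it $C^*_<$ is the normalized Hochschild complex.
\end{proof}

Let $\cC$ be a $\Z$-graded dg category with finitely many objects and finite-dimensional cohomology, such that $H^*\cC(b,b)=\Lambda$ for all $b$. Let $A\subset\N$, and let $a\colon A\to Ob(\cC)$ take every value infinitely often. Denote by $\cC_m$ the directed category with objects $\{t\in A:t\le m\}$ and $hom(s,t)=\cC(a_s,a_t)$ for $s\le t$.

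\begin{lem}\label{l:unravel}
Suppose $HH^*(\cC)=\Lambda$. For each $m$, the restriction $HH^*(\cC_{m'})\to HH^*(\cC_m)$ has rank at most one for all large $m'$.
\end{lem}

\begin{proof}
We use a linear version of Segal's unravelling of a category \cite{Segal}. Consider the bimodule
\[
R(b,c)=\bigoplus_{t_0<\dots<t_k}\cC(a_{t_k},c)\otimes\cC(a_{t_{k-1}},a_{t_k})\otimes\dots\otimes\cC(a_{t_0},a_{t_1})\otimes\cC(b,a_{t_0})[k],
\]
with the bar differential and the composition map $R\to\cC$. It is semifree.

A cycle in the cone of $R(b,c)\to\cC(b,c)$ involves finitely many indices. Choose $t\in A$ larger than all of them with $a_t=c$. Appending the index $t$ and the identity of $c$ is the usual contracting homotopy, and shows that the cycle is a boundary. So $R$ resolves the diagonal bimodule.

Hence $\cC^\vee\otimes_{\cC\otimes\cC^{op}}R$ computes $HH_*(\cC,\cC^\vee)$. The graded dual of this space is $HH^*(\cC)$, so it has dimension one. On the other hand, this complex is the union of the subcomplexes with $t_k\le m$, whose homology is $HH^*(\cC_m)^\vee$ by Lemma \ref{l:directed}. Thus the finite-dimensional spaces $HH^*(\cC_m)^\vee$ have a one-dimensional direct limit, and the assertion follows.
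\end{proof}

\subsection{Pencils of linear Lagrangians}

An ordered collection of pairwise transverse Lagrangian subspaces of $\C^n$ has a directed Fukaya category, whose forward part is given by Floer cochains. We follow the conventions of \cite{GPS}, in which $e^{i\eta}V$ is a positive push-off of $V$ for small $\eta>0$.

\begin{defn}
A \emph{$\delta$-separated pencil}, $0<\delta\le\pi/2$, is a set
\[
\Theta=\{\lambda_1\times\dots\times\lambda_n:\lambda_k\in\Theta_k\}
\]
of subspaces of $\C^n$, where each $\Theta_k$ is a nonempty finite set of real lines through $0\in\C$, any two of which make an angle at least $\delta$.
\end{defn}

Let $A\subset\N=\{1,2,\dots\}$, and let $a\colon A\to\Theta$ take every value infinitely often. The \emph{type} of these data consists of the cyclically ordered sets $\Theta_k$ and the map $a$. If $0<m\eta<\delta$, the subspaces
\begin{equation}\label{e:Vt}
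V_t=e^{-it\eta}a_t,\qquad t\in A,\quad t\le m,
\end{equation}
are pairwise transverse. Let $\cB_m$ be their directed Fukaya category.

\begin{prop}\label{p:pencil}
For each $m$ there is $m^+$, depending only on $m$, the type and the field, with the following property. If $m'\ge m^+$ and $0<m'\eta<\delta$, then $HH^*(\cB_{m'})\to HH^*(\cB_m)$ has rank at most one.
\end{prop}

\begin{proof}
Let $\cW_k$ be the partially wrapped Fukaya category of $\C$, stopped at the $2N$ ends of the $N$ lines in $\Theta_k$. It is Morita equivalent to the path algebra of the linearly oriented quiver $A_{2N-1}$ (see \cite{HKK}). Number the components of the complement of the stop cyclically. Up to shift, the arc from the $i$-th to the $j$-th component is the interval module supported on $\{i,\dots,j-1\}$. So the lines $e^{-i\eta}\lambda$, $\lambda\in\Theta_k$, are the modules $M_i$ supported on $\{i,\dots,i+N-1\}$, $1\le i\le N$.

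These modules split generate. For $i<N$ there is a map between $M_i$ and $M_{i+1}$ whose kernel and cokernel are the simple modules at $i$ and $i+N$, in some order. Since the algebra is hereditary, its cone is a direct sum of shifts of these two. The remaining simple module, at $N$, is then obtained from $M_1$.

Let $\cC$ be the tensor product over $k$ of dg models for the full subcategories on these lines. Its objects are indexed by $\Theta$. It is Morita equivalent to a tensor product of path algebras of type $A$, so $HH^*(\cC)=\Lambda$. By the K\"unneth theorem \cite[Theorem 1.5]{GPS}, $\cC$ embeds fully faithfully in the partially wrapped category $\cW$ of $\C^n$, stopped at the boundary at infinity of the union of the members of $\Theta$. The object indexed by $a_t$ goes to $e^{-i\eta}a_t$. This is isomorphic to $V_t$, because the two are isotopic in the complement of the stop.

Let $s<t$. As $\theta$ decreases from $s\eta$ to $0$, the isotopy $e^{-i\theta}a_s$ is positive and converges to the stop, so it is a cofinal wrapping of $V_s$ \cite[\S2]{GPS}. It stays transverse to $V_t$. Hence $HF^*(V_s,V_t)\to HW^*(V_s,V_t)$ is an isomorphism. Now $\cW$ is a localization of a directed category, which we may take to contain the $V_t$ in their given order. It follows that $\cB_{m'}$ is quasi-isomorphic to $\cC_{m'}$, and Lemma \ref{l:unravel} applies.
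\end{proof}

\section{Fukaya category and the universal cover}

\subsection{Review of the Fukaya category}

\begin{defn}\label{d:brane}
A \emph{brane} is a Lagrangian immersion $L\to X$ of a closed connected manifold, oriented and spin as in the Standing Assumption, such that each component of $L\times_XD$ maps to $D$ by an exact Lagrangian embedding.
\end{defn}

For embedded $L$ this says that $\w$ vanishes on $\pi_2(X,L)$. In general, a boundary condition on $L$ includes a lift of the boundary arc to $L$, and a chord includes lifts of its endpoints. A sphere, disc or teardrop bubble lifts to $D$, with boundary on a single component of $L\times_XD$, and is therefore constant.

Embeddedness is used in the classical constructions only to control these bubbles, so those constructions apply to branes without change. We define $\fuk(X)$ with Floer and perturbation data as in \cite{Seidelbook}, with Novikov weights. The closed-open map counts polygons with an interior marked point constrained by a Morse trajectory. We write its transpose as
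\[
\kappa\colon Z(\cA)\longrightarrow C_*(X),
\]
where $C_*(X)$ is the Morse complex over $\Lambda$. Since $X$ is aspherical, its quantum product is the cup product.

\begin{thm}[\cite{AbGen,Sher,Gan,AFOOO}]\label{t:standard}
Let $\cA\subset\fuk(X)$ be a full subcategory for which $\CO\colon H^*(X;\Lambda)\to HH^*(\cA)$ is injective. Then $\cA$ resolves the diagonal, split generates $\fuk(X)$ and is homologically smooth. Moreover $\OC$ and $\CO$ are isomorphisms.
\end{thm}

The first assertion is the duality between $\CO$ and $\OC$, and the second is Abouzaid's criterion; see \cite[\S2]{Sher}. For the others see \cite{Gan}. We use this theorem only to deduce Corollary \ref{c:main}.

\subsection{Periodic planes}

A \emph{plane} is a properly embedded Lagrangian $P\subset D$ diffeomorphic to $\R^n$. A \emph{periodic plane} is a plane $P$ that is a minimal submanifold, together with a subgroup $\Delta\subset\Gamma$ acting cocompactly on $P$ and a brane structure on $\Delta\bs P$.

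A \emph{periodic system} is a free $\Gamma$-set $I$ with finitely many orbits, together with an equivariant assignment $i\mapsto(P_i,\Delta_i)$ of periodic planes. Each $\gamma\in\Gamma$ identifies $L_i=\Delta_i\bs P_i$ with $L_{\gamma i}$. So we get a category $\cA$ with one object for each orbit. Fix regular Floer and perturbation data for $\cA$ and $\kappa$.

\begin{lem}\label{l:finite}
For each $k$, only finitely many rigid polygons with at most $k$ corners contribute to the operations of $\cA$ and to $\kappa$.
\end{lem}

\begin{proof}
There are finitely many choices of labels, corners and critical points. Two polygons with the same choices glue along their corners to a surface, each of whose boundary circles lifts to one of the $L_i$. The difference of their indices is the Maslov index of this surface.

Along a minimal Lagrangian, the complexified volume form is a parallel section of the canonical bundle. The curvature of that bundle is a nonzero constant multiple of $\w$. So the Maslov index is a fixed nonzero multiple of the area \cite{CG}. Hence the rigid polygons in question all have the same area, and Gromov compactness applies.
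\end{proof}

\subsection{The lifted complex}

Pull all data back to $D$. Let $\wt Z$ be spanned by the words $(y;x_k,\dots,x_1)$ with labels $i_0,\dots,i_k\in I$, whose letters are chords in $D$ between the corresponding planes. Define $\partial$ by \eqref{e:partial}, counting polygons in $D$, with the signs and weights of their projections. In the same way define
\[
\wt\kappa\colon\wt Z\longrightarrow C_*(D),
\]
where $C_*(D)$ is the lifted Morse complex, a free resolution of $\Lambda$ over $\Lambda[\Gamma]$.

A polygon in $D$ is determined by its projection and one of its corners. So these sums are finite by Lemma \ref{l:finite}, and each moduli space upstairs is a union of components of one downstairs. It follows that $\partial^2=0$ and that $\wt\kappa$ is a $\Gamma$-equivariant chain map. Let $\varepsilon\colon\wt Z\to\Lambda$ be $\wt\kappa$ followed by the augmentation.

Two planes \emph{diverge} if, for every $C$, the set of points within distance $C$ of both is compact. Let $S\subset I$ be a finite totally ordered subset whose planes diverge pairwise. The words with labels $i_0<\dots<i_k$ in $S$ span a subcomplex $\wt Z(S)\subset\wt Z$. Define $\cB_S$ to have objects $S$, with $hom(i,j)$ the space of all $\Lambda$-valued functions on the chords from $P_i$ to $P_j$ when $i\le j$, and zero otherwise. Its operations count polygons in $D$. They make sense because only finitely many polygons have given labels and output. For $i<j$ the space $hom(i,j)$ is finite-dimensional.

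\begin{lem}\label{l:dual}
The category $\cB_S$ is directed, and $H_*(\wt Z(S))\cong HH^*(\cB_S)^\vee$, naturally with respect to subsets of $S$. For each $i$, the complex $\wt Z(\{i\})$ contains a cycle on which $\varepsilon$ equals $1$.
\end{lem}

\begin{proof}
The unit, the homotopies expressing unitality and the PSS maps all lift to $D$, as above. So $\cB_S$ is cohomologically unital, and $H^*hom(i,i)=H^*(P_i;\Lambda)=\Lambda$. By construction $\wt Z(S)^\vee=C^*_<(\cB_S)$, so Lemma \ref{l:directed} gives the isomorphism. On $\wt Z(\{i\})$, the functional $\varepsilon$ is the lift of the length zero part of $\CO(1)$. This is the unit of $P_i$, which is nonzero in cohomology.
\end{proof}

\subsection{Descent to finite covers of the branes}

Let $\Gamma'\subset\Gamma$ be normal of finite index. Let $\cA'$ be the category formed by the branes
\[
L_i'=(\Delta_i\cap\Gamma')\bs P_i\longrightarrow X,
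\]
one for each $\Gamma$-orbit, with the same data as $\cA$. Projection of chords defines a $\Gamma$-invariant linear map $\pi'\colon\wt Z\to Z(\cA')$. It need not be a chain map, since polygons may close up in $X$ that do not close up in $D$. Let $\pi\colon C_*(D)\to C_*(X)$ be the projection.

\begin{lem}\label{l:descent}
Given finitely many $\Gamma$-orbits of words in $\wt Z$, there is a $\Gamma'$ such that every word $w$ in them satisfies
\[
\partial\pi'w=\pi'\partial w,\qquad\kappa\pi'w=\pi\wt\kappa w.
\]
\end{lem}

\begin{proof}
A rigid polygon for $\cA'$ gives one for $\cA$. By Lemma \ref{l:finite}, there is an $R$, independent of $\Gamma'$, that bounds the diameter of the lift to $D$ of every polygon contributing to $\partial\pi'w$ or $\kappa\pi'w$. Enlarge $R$ so that it also bounds the diameter of the union of the letters of each $w$. Since $\Gamma$ is residually finite, we can choose $\Gamma'$ so that its nontrivial elements move every point of $D$ by more than $2R$.

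Let $u$ be a contributing polygon. All of its corners, with at most one exception, are projections of letters of $w$. Lift $u$ so that one of these corners becomes that letter. The adjacent sides then lie on the planes prescribed by $w$. Follow such a side, on $P_i$ say, to the next corner, and suppose that this corner is the projection of a letter $x$. Its lift is $\gamma x$ for some $\gamma\in\Delta_i\cap\Gamma'$, because the two chords have the same endpoint in $L_i'$. But $\gamma$ moves that endpoint by at most $2R$, so $\gamma=1$.

Continuing in both directions, we see that the lift of $u$ is counted in $\partial w$, respectively in $\wt\kappa w$. Conversely, distinct polygons counted there have distinct projections. This bijection preserves signs and weights.
\end{proof}

\section{A generation criterion}

\subsection{Planes close to real forms}

\begin{defn}\label{d:close}
Let $Q$ be a real form and $x\in Q$. A plane $P$ is \emph{$\e$-close} to $(Q,x)$ if:
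\begin{enumerate}[(1)]
\item inside $B(x,1/\e)$ it coincides with the exponential graph of a normal field on $Q$ of $C^1$-norm less than $\e$;
\item every point of $P\setminus B(x,1)$ is seen from $x$ at an angle less than $\e$ from $T_xQ$.
\end{enumerate}
We write $P_\nu\to Q$ if this holds for $P_\nu$ with $\e\to0$. We call $Q$ \emph{approximable} if it is a limit of periodic planes.
\end{defn}

Equivalently, $P_\nu\to Q$ means that $P_\nu$ converges to $Q$ as a $C^1$ graph on compact sets, and that every limit in $\overline D$ of points of the $P_\nu$ lies in the closure of $Q$. So the notion does not depend on $x$. Since $G$ acts continuously on $\overline D$,
\begin{equation}\label{e:cont}
P_\nu\to Q\ \text{ and }\ g_\nu\to1\quad\Longrightarrow\quad g_\nu P_\nu\to Q.
\end{equation}
In particular, for any real form $Q$ the set of $g\in G$ such that $gQ$ is approximable is closed.

\begin{lem}\label{l:local}
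Let $Q_1,\dots,Q_m$ be real forms through $x$ with pairwise transverse tangent spaces $V_t=T_xQ_t$. There is an $\e>0$ with the following property. Let $S=\{1,\dots,m\}$ be part of any periodic system, with any Floer data, and suppose that $P_t$ is $\e$-close to $(Q_t,x)$ for all $t$. Then these planes diverge pairwise, and the forward part of $\cB_S$ is quasi-isomorphic to that of the directed Fukaya category of $V_1,\dots,V_m$.
\end{lem}

\begin{proof}
For small $\e$, points of $P_s$ and $P_t$ outside $B(x,1)$, $s\ne t$, subtend at $x$ an angle bounded below. Divergence follows, since $D$ has nonpositive curvature.

\emph{Step 1: changing the data on $D$.} Call data on $D$ \emph{bounded} if the Hamiltonian terms and the compatible almost complex structures are uniformly bounded, with all their derivatives. Data pulled back from $X$ are bounded. For bounded data there are finitely many chords between two distinct planes. By exactness, polygons with strictly increasing labels have bounded energy.

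They also have bounded gradient, for metrics on the domains in which the thin parts are strips of width one. Otherwise we rescale, and translate by $\Gamma$ or, near the boundary, by $\Delta_t$. The limit is a nonconstant holomorphic plane or half-plane of finite energy. It extends to a sphere in $D$ or to a disc on $P_t$, contradicting exactness.

Every point of a domain is at bounded distance from two sides with different labels. By divergence, all the polygons therefore stay in a fixed compact set. The same argument applies to the families of data that define continuation functors and their homotopies. So the forward part of $\cB_S$ is independent, up to quasi-isomorphism, of the choice of bounded data. By exactness, the Novikov weights can be removed by rescaling the generators.

\emph{Step 2: confinement to a ball.} Work in exponential coordinates at $x$, so that $Q_t=V_t$. Let $\lambda$ be the radial primitive of $\w$ given by the Poincar\'e lemma. It vanishes on each $Q_t$. Let $\lambda_s$ be $s^{-2}$ times its pullback under dilation by $s$, so that $\lambda_0$ is the standard Liouville form. Fix $r<1$ so small that $B=B(x,r)$ is a Liouville domain for every $\lambda_s$, $0\le s\le1$.

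For small $\e$ the planes $P_t$ are disjoint outside $B(x,r/4)$. Write $\lambda|_{P_t}=df_t$, where $f_t$ is $C^1$-small in $B(x,2r)$. Using cutoffs in fixed disjoint cones about the $V_t$, choose a function $f$ on $D$ that is $C^1$-small in $B(x,2r)$ and equals $f_t$ on $P_t\setminus B(x,r/2)$. Then $\lambda-df$ is a Liouville form on $B$, and it vanishes on each $P_t\setminus B(x,r/2)$.

Choose bounded data whose Hamiltonian terms are supported inside $B$, and whose almost complex structures are of contact type along $\partial B$. The integrated maximum principle \cite[Lemma 7.2]{AbSe} keeps all polygons in $B$. So we obtain the directed category of the discs $P_t\cap B$ in $(B,\lambda-df)$.

\emph{Step 3: deformation to the linear model.} Near $B$, each $P_t$ is the graph of a small exact form in a Weinstein neighbourhood of $Q_t$. Scale these forms to zero, choosing $f$ as in Step 2 throughout and ending with $f=0$. Then deform $\lambda_1$ to $\lambda_0$ through the $\lambda_s$. This is a deformation of Liouville domains with exact Lagrangian discs whose Legendrian boundaries remain disjoint. It therefore preserves the directed category up to quasi-isomorphism, and it ends at the linear configuration. None of the conditions on $\e$ involved the original Floer data.
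\end{proof}

\subsection{Construction of Hochschild cycles}

Let $\cR$ be a $G$-orbit of real forms, and put $\cR^\bullet=\{(Q,x):x\in Q\in\cR\}$. This is a homogeneous space for $G$. It is preserved by rotating $Q$ about $x$ by a complex scalar of modulus one, since such rotations belong to $G$. We consider a closed manifold $E$ with a map $p\colon E\to X$, in one of two situations.

\begin{enumerate}[(A)]
\item $D$ is a product of balls, and $\cR$ is the orbit of the product of the real balls. The manifold $E$ is the bundle of ordered splittings into orthogonal complex lines of the tangent spaces to the factors. We denote these lines by $\ell_1,\dots,\ell_n$.
\item $D$ and $\cR$ are arbitrary, and $p$ is given with a continuous lift $E\to\Gamma\bs\cR^\bullet$.
\end{enumerate}

In situation (A) the isotropy group of a point of $D$ is the product of the unitary groups of the factors. So every sum of real lines $\lambda_k\subset\ell_k$ is tangent to a member of $\cR$.

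\begin{thm}\label{t:criterion}
Suppose that every member of $\cR$ is approximable. In either situation there is a finite collection $\cA'$ of branes such that
\[
\ker\bigl(\CO\colon H^*(X;\Lambda)\to HH^*(\cA')\bigr)\subset\ker\bigl(p^*\colon H^*(X;\Lambda)\to H^*(E;\Lambda)\bigr).
\]
Their lifts can be taken from any $\Gamma$-invariant family of periodic planes that approximates all members of $\cR$. In situation (A), $\CO$ is injective.
\end{thm}

\begin{proof}
In situation (A), $E$ is an iterated complex projective bundle, so $p^*$ is injective. Hence the last assertion follows from the first. Let $\wt E=E\times_XD$ and $d=\dim E$.

\emph{Step 1: real forms attached to a triangulation.} Choose triangulations of $E$, indexed by $\nu$, whose mesh tends to zero and in which each vertex has at most $N$ neighbours, with $N$ independent of $\nu$. Edgewise subdivisions of a fixed triangulation will do. Colour the vertices with $N+1$ colours so that neighbours have different colours, and lift everything to $\wt E$. Put $\delta=\pi/(2N+2)$.

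In situation (A), fix invariant unitary connections on the $\ell_k$, and compare nearby fibres by parallel transport along short geodesics. At each vertex $v$ choose real lines $\lambda_k(v)\subset\ell_k$, equivariantly, so that $\lambda_k(v)$ and $\lambda_k(v')$ make an angle at least $\delta$ whenever $v,v'$ are neighbours. This can be done one vertex of $E$ at a time, since the neighbours exclude arcs of total length at most $2N\delta<\pi$. For a simplex $\sigma$, let $J_\sigma$ be the set of $n$-tuples of its vertices. For $j=(v_1,\dots,v_n)$ let $x_j\in D$ be the image of $v_1$. Let $Q_j$ be the real form through $x_j$ tangent to the sum of the lines $\lambda_k(v_k)$, transported to $v_1$.

In situation (B), let $J_\sigma$ be the set of vertices of $\sigma$, and let $(Q_j,x_j)$ be the image of the vertex $j$ in $\cR^\bullet$.

In both cases $J=\bigcup_\sigma J_\sigma$ is a free $\Gamma$-set. The vertex colours give an invariant map $c\colon J\to\Z/C$, with $C=(N+1)^n$, that is injective on each $J_\sigma$.

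\emph{Step 2: constants independent of $\nu$.} Consider the types, in the sense of Proposition \ref{p:pencil}, for which $A$ is a union of residue classes modulo $C$ and $a_t$ depends only on $t$ modulo $C$. There are finitely many. So we can choose
\[
C=m_0<m_1<\dots<m_d,\qquad\eta=\delta/(2m_d),
\]
such that $HH^*(\cB_{m_{k+1}})\to HH^*(\cB_{m_k})$ has rank at most one, for all $k<d$ and all $\delta$-separated pencils of these types.

\emph{Step 3: the periodic system.} Put
\[
I=\{(j,t):j\in J,\ 1\le t\le m_d,\ t\equiv c(j)\bmod C\}.
\]
For $i=(j,t)$, let $Q_i$ be $Q_j$ rotated about $x_j$ by $e^{-it\eta}$. Choose, equivariantly, a periodic plane $P_i$ that is $1/\nu$-close to $(Q_i,x_j)$. For a simplex $\sigma$ let
\[
S_\sigma^k=\{(j,t)\in I:j\in J_\sigma,\ t\le m_k\}.
\]
This set is totally ordered by $t$, and it increases with $\sigma$ and with $k$. We claim that for large $\nu$ and every $\sigma$, the planes of $S^d_\sigma$ diverge pairwise and
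\begin{equation}\label{e:rank}
H_*(\wt Z(S_\sigma^k))\longrightarrow H_*(\wt Z(S_\sigma^{k+1}))\quad\text{has rank at most one for all }k<d.
\end{equation}

Otherwise the claim fails for simplices $\sigma_\nu$ with $\nu\to\infty$. Translate by $\Gamma$ and pass to a subsequence, so that the $\sigma_\nu$ converge to a point of $\wt E$ over some $x\in D$ and all have the same set of colours. In situation (A), arrange also that the lines attached to the vertices of each colour converge. The spaces $T_{x_j}Q_j$, $j\in J_{\sigma_\nu}$, then converge to the members of a $\delta$-separated pencil in $T_xD$, and every member occurs. In situation (B) this pencil has a single member.

By \eqref{e:cont}, the planes of $S^d_{\sigma_\nu}$ converge to real forms through $x$ with tangent spaces \eqref{e:Vt}, for one of the types in Step 2. Lemmas \ref{l:local}, \ref{l:dual} and \ref{l:directed} now show that the claim holds for $\sigma_\nu$ when $\nu$ is large. This is a contradiction. We fix a $\nu$ for which the claim holds.

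\emph{Step 4: acyclic carriers.} We construct an equivariant chain map $\alpha\colon C_*(\wt E)\to\wt Z$ on simplicial chains such that $\varepsilon\alpha$ is the augmentation and
\[
\alpha(\sigma)\in\wt Z(S^{\dim\sigma}_\sigma).
\]
Since $\Gamma$ acts freely, it suffices to treat one simplex in each orbit. For a vertex $v$, Lemma \ref{l:dual} provides a cycle $\alpha(v)$ with $\varepsilon\alpha(v)=1$.

Let $\sigma$ have dimension $k+1$, and let $v$ be one of its vertices. Then $\alpha(\partial\sigma)$ and $\alpha(v)$ are cycles in $\wt Z(S^k_\sigma)$, on which $\varepsilon$ takes the values $0$ and $1$. By \eqref{e:rank}, the class of $\alpha(\partial\sigma)$ in $H_*(\wt Z(S_\sigma^{k+1}))$ is a multiple of that of $\alpha(v)$. Applying $\varepsilon$ shows that the multiple is zero. Let $\alpha(\sigma)$ be a primitive of $\alpha(\partial\sigma)$, corrected by a multiple of $\alpha(v)$ so that $\varepsilon\alpha(\sigma)=0$.

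Both $\wt\kappa\alpha$ and the map induced by $p$ are equivariant chain maps $C_*(\wt E)\to C_*(D)$ that preserve the augmentation. Their difference lands in the kernel of the augmentation, which is acyclic. Since $C_*(\wt E)$ is a bounded complex of free $\Lambda[\Gamma]$-modules, they are equivariantly homotopic.

\emph{Step 5: descent.} Only finitely many orbits of words occur in the chains $\alpha(\sigma)$. Choose $\Gamma'$ for them by Lemma \ref{l:descent}. Then $\pi'\alpha$ is a $\Gamma$-invariant chain map, so it induces a chain map
\[
\bar\alpha\colon C_*(E)\longrightarrow Z(\cA').
\]
By Step 4 and the same lemma, $\kappa\bar\alpha$ induces $p_*$ on homology. For $u\in H^*(X;\Lambda)$ and $z\in H_*(E;\Lambda)$ we get
\[
\ip{\CO(u),\bar\alpha_*z}=\ip{u,\kappa_*\bar\alpha_*z}=\ip{p^*u,z}.
\]
So $\CO(u)=0$ implies $p^*u=0$.
\end{proof}

\section{Applications to locally symmetric spaces}

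\subsection{Closed real forms}\label{s:closed}

We say that a real form $Q$ \emph{closes up} if its stabilizer in $\Gamma$ acts cocompactly on it. Then $gQ$ closes up for every $g$ in the commensurator of $\Gamma$. If $\Gamma$ is arithmetic, the commensurator is dense in $G$ \cite{Mor}. So in that case every member of $GQ$ is a limit of real forms that close up.

For the three classical groups in Theorem \ref{t:higher}, the \emph{standard} real forms are the fixed sets of the following involutions:
\begin{itemize}
\item for $SU(p,q)$, complex conjugation in an orthonormal basis of $\C^{p,q}$;
\item for $Sp(2g,\R)$, a linear anti-symplectic involution of $\R^{2g}$;
\item for $SO_0(m,2)$, the reflection in a negative vector of $\R^{m,2}$.
\end{itemize}
For a product of such groups we take products. The standard real forms make up one $G$-orbit.

\begin{example}\label{ex:forms}
Suppose that $Q$ is the fixed set of an isometric involution $\theta$ that commensurates $\Gamma$. Then $Q$ closes up, because it covers a component of the fixed set of $\theta$ on the closed manifold $(\Gamma\cap\theta\Gamma\theta)\bs D$.

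Such a $\theta$ exists for the usual arithmetic lattices over a totally real field $F$. For a Hermitian form over a CM extension of $F$, diagonalize the form and conjugate the coordinates. When $D$ is a ball, these are the lattices of the first type. For a quadratic form, reflect in a rational vector that is negative at all indefinite places. For a Hermitian form over a quaternion algebra, diagonalize the form and conjugate by a pure quaternion whose square is positive at the split real places. In the last two cases the required element exists by weak approximation. Every cocompact lattice in $Sp(2g,\R)$, $g\ge2$, is commensurable with one of the last kind \cite{Mor}.
\end{example}

\begin{proof}[Proof of Theorem \ref{t:higher}]
(1) The real forms of $\B^n$ form one orbit, and those that close up are dense in it. A closed real hyperbolic manifold has a stably parallelizable finite cover \cite{Sul}, so these real forms can be made into periodic planes. Apply Theorem \ref{t:criterion} in situation (A).

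(2) Here $\cR$ is the set of maximal flats. Those that close up are dense, for any cocompact lattice \cite[Lemma 8.3]{Mos}, and their quotients are finitely covered by tori. Again situation (A) applies.

(3) No spin structures are needed, so every standard real form is approximable. Each factor of $D$ gives tautological Hermitian vector bundles on $X$. These are the positive and negative subspaces of $\C^{p,q}$, the space $\R^{2g}$ with its compatible complex structure, and the oriented negative plane in $\R^{m,2}$. Let $E\to X$ parametrize splittings of all these bundles into orthogonal complex lines, together with a real line in each complex line.

A point of $E$ determines an involution of the listed kind in each factor, and so a standard real form through the corresponding point. Thus we are in situation (B). Moreover $E$ is obtained from $X$ by repeatedly projectivizing complex and real vector bundles. By the Leray--Hirsch theorem, $p^*$ is injective in characteristic two.
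\end{proof}

\begin{remark}
In Example \ref{ex:forms} we may shrink $\Gamma'$ until every $P_i$ has embedded image in $X'=\Gamma'\bs D$. Step 5, applied to $\Gamma'$-coinvariants, then proves injectivity of $\CO$ for $X'$, with branes that are finite covers of embedded totally geodesic Lagrangians. Real Lagrangians in characteristic two were used earlier for generation in toric Fano manifolds, by different methods \cite{Ton,EL}.
\end{remark}

\subsection{Minimal Lagrangians in complex hyperbolic surfaces}

Let $D=\B^2$, scaled to have sectional curvature in $[-4,-1]$, so that $G=PU(2,1)$. Fix a real form $Q\cong\Hy^2$. Let $H\cong PSL(2,\R)$ be the identity component of its stabilizer, and let $\xi_0\colon\partial\Hy^2\to\partial D$ be the boundary map. Fix a Riemannian metric on $\partial D$. We use the following extension of the work of Kahn and Markovic \cite{KM} and Hamenst\"adt \cite{Ham}.

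\begin{thm}[{\cite[Theorem D]{KLM}}]\label{t:KLM}
For every $\zeta>0$ there are a cocompact Fuchsian group $\Gamma_0$, a homomorphism $\rho\colon\Gamma_0\to\Gamma$, and a continuous $\rho$-equivariant map $\xi\colon\partial\Hy^2\to\partial D$ with the following property. For each $h\in PSL(2,\R)$ there is a $g\in G$ such that $g\circ\xi\circ h$ is uniformly within $\zeta$ of $\xi_0$.
\end{thm}

This is their theorem for the $\mathfrak{sl}_2$-triple spanning the Lie algebra of $H$, with the definition of a $\zeta$-Sullivan map written out. That triple is even and has compact centralizer. It satisfies their flip assumption, because the reflection of $Q$ in a geodesic is induced by an element of the circle of rotations about the complex line containing that geodesic.

Minimal Lagrangians for nearly Fuchsian representations in $PU(2,1)$ were studied by Loftin and McIntosh \cite{LM}. We need an existence statement that is uniform in the genus.

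\begin{prop}\label{p:minimal}
For every $\e>0$ there is a minimal Lagrangian immersion of a closed oriented surface in $X$ whose second fundamental form has norm at most $\e$.
\end{prop}

\begin{proof}
Apply Theorem \ref{t:KLM} with $\zeta$ small. After passing to a subgroup of finite index, $\Sigma=\Gamma_0\bs\Hy^2$ is a closed oriented surface.

We first extend $\xi$ by the barycentre construction of \cite{DE,BCG}. Let $b_\theta$ be the Busemann function of $\theta\in\partial D$, normalized at a base point, and let $\nu_z$ be the visual measure of $z\in\Hy^2$. Put
\[
F_\xi(z,y)=\int_{\partial\Hy^2}b_{\xi(\theta)}(y)\,d\nu_z(\theta).
\]
This function is convex in $y\in D$. For $\xi=\xi_0$ it has a critical point at $y=z$, because the rotations of $Q$ about $z$ fix no nonzero vector of $T_zD$. The critical point is nondegenerate, because the Hessian of $b_\theta$ vanishes only along the geodesic pointing to $\theta$.

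If $\xi$ is uniformly close to $\xi_0$, then $F_\xi$ is close to $F_{\xi_0}$ on compact sets, with any given number of derivatives. The construction is natural under $PSL(2,\R)\times G$, up to adding functions of $z$. So for small $\zeta$ and every $z$, the function $F_\xi(z,\cdot)$ has a unique minimum $f(z)$. The map $f\colon\Hy^2\to D$ is smooth and $\rho$-equivariant. On each unit ball it is $C^4$-close to an isometric embedding into a real form, uniformly as $\zeta\to0$. It descends to an immersion of $\Sigma$ in $X$.

Next we make this immersion minimal. Regard the mean curvature of the graph of a normal field as a map $C^{2,1/2}\to C^{0,1/2}$, where the norms are suprema of H\"older norms on unit balls. Its value at zero tends to zero with $\zeta$, and its quadratic remainder is bounded uniformly. On a real form its linearization is $-(\nabla^*\nabla+c)$, where $c>0$ because $D$ is negatively curved. On $\Sigma$, the linearization differs from $-(\nabla^*\nabla+c)$ by an operator of small norm.

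The operator $\nabla^*\nabla+c$ on the normal bundle of $\Sigma$ is invertible, and the maximum principle gives
\[
\sup|s|\le c^{-1}\sup|(\nabla^*\nabla+c)s|.
\]
By the interior Schauder estimates, its inverse is bounded independently of $\Sigma$. The contraction principle now yields a minimal immersion whose $C^2$-distance from $f$ tends to zero with $\zeta$. Its second fundamental form tends to zero, and its tangent planes are nearly Lagrangian.

In particular it has no complex points. Wolfson \cite{Wol} proved that a closed minimal surface without complex points, in a K\"ahler--Einstein surface of negative scalar curvature, is Lagrangian.
\end{proof}

\begin{lem}\label{l:flat}
For small $\e$, the universal cover of such a surface embeds in $D$ as a plane $P$. For every $x\in P$, this plane is $\e'$-close to the real form tangent to it at $x$, where $\e'\to0$ as $\e\to0$.
\end{lem}

\begin{proof}
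An intrinsic geodesic starting at $x$ has curvature at most $\e$ in $D$. Along it, let $r$ be the distance from $x$, and let $\psi$ be the angle between its tangent and the radial direction. Hessian comparison gives
\[
r'=\cos\psi,\qquad\psi'\le\e-\coth r\,\sin\psi.
\]
Hence $\sin\psi\le\e\tanh r$ and $r'\ge\sqrt{1-\e^2}$. So the universal cover is properly embedded.

The direction in which the geodesic is seen from $x$ turns with speed at most $\sin\psi/\sinh r\le\e/\cosh r$. Its total change is therefore $O(\e)$, which is condition (2) of Definition \ref{d:close}. The bound on $r'$ also shows that $P\cap B(x,R)$ lies in an intrinsic ball of radius $R/\sqrt{1-\e^2}$. For fixed $R$, such balls converge in $C^1$ to balls in the tangent real form as $\e\to0$. This gives condition (1).
\end{proof}

The last step applies Ratner's theorem to limits of nearly geodesic minimal surfaces. This idea comes from the study of hyperbolic three-manifolds; see \cite{Lab}.

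\begin{proof}[Proof of Theorem \ref{t:surface}]
If some real form closes up, then $\Gamma$ is arithmetic by hypothesis, and Theorem \ref{t:higher}(1) applies. So assume that none does. Let
\[
\Omega=\{\Gamma g\in\Gamma\bs G:\ gQ\text{ is approximable}\}.
\]
This set is closed, and it is invariant under right multiplication by $H$.

It is also nonempty. Oriented surfaces are spin, so Proposition \ref{p:minimal} and Lemma \ref{l:flat} give periodic planes $P_\nu$ that are $1/\nu$-close to pointed real forms $(Q_\nu,x_\nu)$. After translating by $\Gamma$ and passing to a subsequence, the $(Q_\nu,x_\nu)$ converge. Their limit is approximable by \eqref{e:cont}.

The group $H$ is generated by unipotent elements. By Ratner's theorem \cite{Rat}, the closure of an $H$-orbit in $\Gamma\bs G$ is an orbit of a closed connected subgroup containing $H$. Since $\mathfrak{su}(2,1)/\mathfrak{so}(2,1)$ is an irreducible $H$-module, that subgroup is $H$ or $G$. A closed $H$-orbit would be compact, and would give a real form that closes up. So every $H$-orbit is dense, and $\Omega=\Gamma\bs G$. Theorem \ref{t:criterion}, in situation (A), completes the proof.
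\end{proof}

\end{document}
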